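\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amsthm,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}{Assumption}
\newcommand\PH{\mathbf{PH}}
\newcommand\AM{\mathbf{AM}}
\newcommand\PsP{\mathbf{P}^{\#\mathbf{P}}}
\newcommand\CeP{\mathbf{C_{=}P}}
\newcommand\coCeP{\mathbf{coC_{=}P}}
\newcommand\F{\mathbb{F}_2}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\ket[1]{|#1\rangle}
\title{On the Hardness of Quantum Fourier Sampling\\ from Learning with Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Fefferman and Umans \cite{FU}, following Aaronson and Arkhipov \cite{AA}, showed that Quantum Fourier Sampling has no approximate classical simulation unless the $\PH$ collapses, provided that certain polynomials are $\#\mathbf P$-hard to approximate on average. Boson Sampling and IQP sampling rest on conjectures of the same type, and none has been proved.

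In this work we obtain the collapse without any such conjecture and without anti-concentration. We assume instead that Learning with Errors (LWE), with polynomial modulus, is subexponentially hard for classical circuits. Under this assumption, a classical algorithm that approximately samples from the Fourier distribution of a given Efficiently Specifiable polynomial implies $\PsP=\PH=\AM$.

The theorem also extends the earlier one in three ways:
\begin{enumerate}
\item It excludes total variation error as large as $1-2^{-s^{c}}$ on instances of length $s$, for a constant $c>0$. The earlier argument needs inverse polynomial error.
\item The hierarchy collapses to its second level rather than its third.
\item It covers every distribution on the variables considered in \cite{FU}, and it also holds for commuting (IQP) circuits with gates on at most three qubits.
\end{enumerate}
\end{abstract}

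\section{Introduction}
Terhal and DiVincenzo \cite{TD} and Bremner, Jozsa and Shepherd \cite{BJS} showed that very simple quantum circuits cannot be simulated exactly unless the $\PH$ collapses. Fujii et al.\ \cite{Fujii} brought such collapses down to $\AM$. These proofs use a single output probability that is exponentially small. A sampler that may err in total variation distance can ignore that output.

Aaronson and Arkhipov \cite{AA}, Bremner, Montanaro and Shepherd \cite{BMS}, and Fefferman and Umans \cite{FU} deal with this by arguing that an approximate sampler is right on \emph{most} outputs. They then conjecture that most output probabilities are hard to estimate. Several of their auxiliary questions have since been answered. Koehler and Leung \cite{KL} proved anti-concentration for the Gaussian permanent. The ``Squashed QFT'' of \cite{FU} is a Kravchuk transform, which now has efficient approximate circuits \cite{IJJS,GK}. Average-case hardness, however, is known only for errors much smaller than those required \cite{BDFH}. Aaronson and Chen \cite{AC} showed that no relativizing proof can derive the collapse from an approximate sampler.

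Cryptography gives a second route to quantum advantage. LWE \cite{Regev} yields \emph{interactive} proofs of quantumness \cite{BCMVV,Mahadev}, but these do not show that any distribution is hard to sample. A one-round protocol would show this. Such protocols have been built using random oracles \cite{BKVV}, knowledge assumptions \cite{AGGM}, or obfuscation of quantum circuits \cite{GGHL}. Their soundness cannot be reduced in a black-box way to a quantum-hard assumption alone, since the reduction could be run with the honest quantum prover \cite{MY,TZ}.

In this work we combine the two routes. We use LWE to prevent the errors of a classical sampler from concentrating on the one output that is hard. The worst-case argument for exact sampling then applies.

The closest work in technique is the very recent one of Chen, Cheng and Yu \cite{CCY}, who verify $\mathbf{BQP}$ computations non-interactively from subexponential LWE. They show that the expected decoded outcomes of an efficient prover agree with one common pseudo-state. Our Lemma \ref{consistency} is a statement of that kind, and we claim no novelty for the principle. Verifying $\mathbf{BQP}$ does not by itself show that anything is classically hard. The new steps here are Theorem \ref{white}, which extracts an exponentially precise classical sampler from a crude one, and Theorem \ref{quantum}, which implements the quantum side with commuting gates.

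\section{Overview}
\subsection{Our Goals}
The ideal statement is that approximate classical Fourier sampling collapses the $\PH$, with no further hypothesis. We do not prove it. We prove it under a standard cryptographic assumption, one that is believed to hold even against quantum computers.

As in \cite{AA,BMS}, and in the definition of $\mathbf{SampBPP}$, our Samplers receive a description of the instance. The Samplers of \cite{FU} receive only its size, and our theorem does not apply to that input-free model.

\subsection{Our Results}
The terms in the following statement are defined in Section \ref{prelim}.

\begin{theorem}[Main Theorem]\label{main}
Under Assumption \ref{lwe} there is a constant $c>0$ such that $\PsP=\PH=\AM$ whenever either of the following classes has a Sampler with error $1-2^{-|\Phi|^c}$:
\begin{enumerate}
\item the IQP distributions $\cD_\Phi$;
\item the distributions $\cD_{Q_\Phi,\nu}$, where $Q_\Phi$ is the Efficiently Specifiable family of Section \ref{espoly} and $\nu$ is any standard distribution.
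\end{enumerate}
\end{theorem}

In Section \ref{qsec} we define a matrix that hides a subspace $W\subseteq\F^N$. With the secret key, an answer to this matrix decodes to a position $x$ modulo $W$ and a Fourier outcome $y$ along $W$. For $W=\{0,A\}$ and a fixed cubic polynomial $F$, we show that an IQP circuit produces answers that satisfy
\[A\cdot y=F(x)+F(x+A).\]
This is the equation of \cite{BKVV}, with $F$ in place of their random oracle.

In Section \ref{csec} we take a classical algorithm that satisfies the equation with bias $\lambda$, and run it on a matrix hiding an $n$-dimensional subspace. It cannot tell the difference. We show that its decoded output is the Fourier distribution of a random cubic polynomial with weight $\lambda$, plus the uniform distribution with weight $1-\lambda$, up to error $2^{-n^4/4}$. There are at most $2^{n^3}$ cubic polynomials, so this formula is accurate even for the hardest one.

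Section \ref{espoly} transfers the result to Efficiently Specifiable polynomials, and Section \ref{together} completes the proof.

\section{Quantum and Cryptographic Preliminaries}\label{prelim}
We write $\omega=e^{2\pi i/q}$, where $q$ is the modulus in use, and $|z|$ for the Hamming weight of a bit string. Distances in $\Z_q$ are cyclic. All asymptotic statements are for sufficiently large parameters.

\begin{definition}[$\cD_\Phi$]
An \emph{instance} is a polynomial $\Phi$ of degree at most $3$ in $L$ Boolean variables, with coefficients in $\Z_q$, where $q$ is a power of two and $4\le q\le L$. It is given by its list of coefficients, whose bit length is $|\Phi|$. For $y\in\{0,1\}^L$,
\[\Pr_{\cD_\Phi}[y]=\Big|2^{-L}\sum_{z\in\{0,1\}^L}\omega^{\Phi(z)}(-1)^{y\cdot z}\Big|^2 .\]
\end{definition}
This distribution is sampled exactly by an IQP circuit: Hadamard gates, one diagonal gate per monomial, and Hadamard gates again.

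\begin{definition}[Efficiently Specifiable polynomials \cite{FU}]
A homogeneous multilinear polynomial $Q$ with $0/1$ coefficients is \emph{Efficiently Specifiable} if its monomials are enumerated by an injection that can be computed and inverted in polynomial time. For a family $Q_\Phi$, both algorithms also receive $\Phi$.

A distribution $\nu$ is \emph{standard} if it is uniform on the $\ell$-th roots of unity for some $\ell\ge2$, or is the law $\mathcal B(0,k)$ of a sum of $k\ge1$ random signs. We allow $\ell$ and $k$ to have $\mathrm{poly}(|\Phi|)$ bits. On assignments $X$ to the variables of $Q$, put
\[\Pr_{\cD_{Q,\nu}}[X]\ \propto\ |Q(X)|^2\prod_i\nu(X_i).\]
\end{definition}
These are the distributions called $\cD_{Q,\ell}$ and $\cD_{Q,k}$ in \cite{FU}. It is shown there that a quantum computer samples the former efficiently.

\begin{definition}[Sampler]
A \emph{Sampler with error $\epsilon$} for a class of distributions indexed by instances is a classical randomized polynomial-time algorithm. On every sufficiently long input $\Phi$, its output is within total variation distance $\epsilon$ of the distribution indexed by $\Phi$.
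\end{definition}

\begin{assumption}[Subexponential LWE]\label{lwe}
For $\kappa$ a power of two, let $q=\kappa^{20}$ and $m=\kappa^3$. Let $P\in\Z_q^{m\times\kappa}$, $s\in\Z_q^\kappa$ and $u\in(\mathbb R/q\Z)^m$ be uniform, and let $e$ have independent Gaussian entries of mean $0$ and variance $\kappa$. There is a rational $\delta\in(0,1)$ such that, for every polynomial $p$ and all large $\kappa$, no classical circuit of size $p(\kappa)$ distinguishes $(P,Ps+e \bmod q)$ from $(P,u)$ with advantage greater than $2^{-\kappa^\delta}$.
\end{assumption}

We make this assumption from now on. Given $n$, we set $N=3n^4$, let $\kappa$ be the least power of two with $\kappa^\delta\ge2N$, and put $D=\kappa+N$. Thus $N\le\kappa$, and all parameters are polynomial in $n$. Real numbers and biased coins are handled to enough bits that each experiment changes by at most $2^{-\kappa}$. Our bounds absorb these errors.

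We also need a way to read a phase. For $\theta\in\Z_q$ and even $k$, let
\[\ket{\theta}_k=\Big(\frac{\ket0+\omega^\theta\ket1}{\sqrt2}\Big)^{\otimes k}.\]
To \emph{read} $k$ qubits, measure half in the $X$ basis and half in the $Y$ basis, and round the resulting angle estimate to $\Z_q$. By Hoeffding's inequality, for any $\beta\in(0,1)$,
\begin{equation}\label{read}
\Pr[\text{the reading of }\ket\theta_k\text{ is farther than }\beta q\text{ from }\theta]\le4e^{-\Omega(k\beta^2)}.
\end{equation}

\section{Passing a Hidden Subspace Test on a Quantum Computer}\label{qsec}
Our keys are in the style of lossy functions \cite{PW} and inner-product encryption \cite{ALS}. For a subspace $W\subseteq\F^N$, let $H$ be a $0/1$ matrix that is, over $\F$, a projection with kernel $W$. It is computed from $W$ by a fixed rule. Modulo $2$ we have $Hv\in v+W$ for all $v$, and so $B^\top H=B^\top$ for all $B\in W^\perp$.

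\begin{definition}[Key for $W$]
Choose $P\in\Z_q^{m\times\kappa}$, $S\in\Z_q^{\kappa\times N}$ and $T\in\{0,1\}^{N\times m}$ uniformly. Let $E\in\mathbb R^{m\times N}$ have independent Gaussian entries of mean $0$ and variance $4\kappa^2$, and let $\lfloor E\rceil$ be its entrywise rounding. The secret key is $(S,T)$, and the public key is
\[M=\begin{pmatrix}P&C\\ TP&TC+\frac q2H\end{pmatrix}\in\Z_q^{(m+N)\times D},\qquad C=PS+\lfloor E\rceil .\]
An \emph{answer} is a pair $c=(c',c'')\in\Z_q^m\times\Z_q^N$, $\xi=(\xi',\xi'')\in\Z_q^\kappa\times\Z_q^N$. To \emph{decode} it, put
\[\tau=c''-Tc',\qquad \eta=\xi''-S^\top\xi',\]
and draw $x,y\in\F^N$ with independent coordinates such that
\[\E(-1)^{x_j}=\cos(2\pi\tau_j/q),\qquad \E(-1)^{y_j}=\cos(2\pi\eta_j/q).\]
\end{definition}

A \emph{prover} is an algorithm that maps public keys to answers. Malformed outputs are replaced by the zero answer. We split the $N$ coordinates into $n^4$ \emph{blocks} of three and put
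\[F(x)=x_1x_2x_3+x_4x_5x_6+\dots+x_{N-2}x_{N-1}x_N .\]

\begin{definition}[The test]
Choose $A\in\F^N$ uniformly, generate a key for $\{0,A\}$, give $M$ to the prover, and decode its answer. The \emph{score} is $Z=(-1)^{A\cdot y+F(x)+F(x+A)}$. The prover \emph{passes} if $Z=1$, and its \emph{bias} is $\lambda=\E Z$.
\end{definition}

\begin{theorem}[Quantum Sampling Theorem]\label{quantum}
From $M$ one can compute in polynomial time an instance $\Phi_M$ with modulus $q$. A fixed polynomial-time map turns a sample of $\cD_{\Phi_M}$ into an answer that passes the test with probability $1-O(1/\kappa)$.
\end{theorem}
\begin{proof}
We first analyze an ideal prover, which acts as follows.
\begin{enumerate}
\item With $k_1=\kappa^9$, and writing $v$ for the last $N$ coordinates of $w$, prepare
\[\Psi=q^{-D/2}\sum_{w\in\Z_q^D}(-1)^{F(v)}\ket w\otimes\bigotimes_{i=1}^{m+N}\ket{(Mw)_i}_{k_1}.\]
\item Read the $m+N$ groups of qubits, which we call probes, to obtain $c$.
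\item Measure the first register in the basis $\chi_\xi=q^{-D/2}\sum_w\omega^{\xi\cdot w}\ket w$ to obtain $\xi$.
\end{enumerate}
Fix $A$ and a key in which all entries of $\lfloor E\rceil$ have absolute value at most $\kappa^2$. This excludes a set of keys of probability $e^{-\Omega(\kappa)}$. Put $f(x)=(-1)^{F(x)+F(x+A)}$.

\emph{The decoded position.} Suppose that $w$ were measured in the standard basis. By \eqref{read}, every entry of $c$ is within $q/\kappa^4$ of the corresponding entry of $Mw$, except with probability $e^{-\Omega(\kappa)}$. The vector $Mw$ itself would give $\tau=\frac q2Hv$, so each $\tau_j$ is within $(m+1)q/\kappa^4\le2q/\kappa$ of $\frac q2(Hv)_j$. Hence $x=Hv\bmod 2$ except with probability $O(N/\kappa^2)=O(1/\kappa)$. In that case $x\in\{v,v+A\}$ modulo $2$, and $f(x)=f(v)$.

Regard the decoder's coins as an extra register. Then $f(x)$ is a $\pm1$-valued observable $O$ on the probes and coins. It commutes with the diagonal observable $O'=f(v)$ on the first register, and we have shown that
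\begin{equation}\label{pos}
\|O\Psi-O'\Psi\|=O(\kappa^{-1/2}).
\end{equation}

\emph{The decoded Fourier outcome.} Let $a$ be either $A$, as a $0/1$ vector, or twice a standard basis vector $e_j$. Put $r=(-Sa,a)$, and let $U_a\ket w=\ket{w+r}$. Since $Ha$ is even,
\[Mr=(\lfloor E\rceil a,\ T\lfloor E\rceil a),\]
and its entries have absolute value at most $2\kappa^6$. There are at most $2\kappa^{12}$ probe qubits. So the probe states for $w$ and $w-r$ differ in norm by $O(\kappa^{18}/q)=O(\kappa^{-2})$. It follows that
\begin{equation}\label{shift}
\|U_{2e_j}\Psi-\Psi\|=O(\kappa^{-2}),\qquad\|U_A\Psi-O'\Psi\|=O(\kappa^{-2}).
\end{equation}
The eigenvalue of $U_a$ on $\chi_\xi$ is $\omega^{-\xi\cdot r}=\omega^{-a\cdot\eta}$. Thus the ideal prover and the decoder jointly measure $O$ and all the $U_a$. Write $\|\cdot\|_2$ for the root mean square over their outcomes. Then \eqref{pos} and \eqref{shift} give
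\[\|\omega^{-2\eta_j}-1\|_2=O(\kappa^{-2}),\qquad\|\omega^{-A\cdot\eta}-f(x)\|_2=O(\kappa^{-1/2}).\]
For fixed $\eta$,
\[\E|(-1)^{y_j}-\omega^{-\eta_j}|^2=2\sin^2(2\pi\eta_j/q)=\tfrac12|\omega^{-2\eta_j}-1|^2 .\]
Replacing the factors one at a time gives $\|(-1)^{A\cdot y}-\omega^{-A\cdot\eta}\|_2=O(N\kappa^{-2})$. Therefore $\|(-1)^{A\cdot y}-f(x)\|_2=O(\kappa^{-1/2})$, and the ideal prover fails with probability $O(1/\kappa)$.

\emph{Removing the Fourier transform over $\Z_q$.} We store each coordinate of $w$ as a Hamming weight. Let $k_2=\kappa q^2$, and let $J$ be the linear map that sends the one-coordinate Fourier vector $\chi_\theta$ to $\ket\theta_{k_2}$. For every $\varphi:\Z_q\to\mathbb C$,
\begin{equation}\label{unary}
J\Big(q^{-1/2}\sum_{t\in\Z_q}\varphi(t)\ket t\Big)=2^{-k_2/2}\sum_{z\in\{0,1\}^{k_2}}\varphi(|z|)\ket z ,
\end{equation}
because this holds when $\varphi$ is a character.

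Let $J'\chi_\theta$ be the normalized projection of $\ket\theta_{k_2}$ onto the subspace where the reading is $\theta$. Then $J'$ is an isometry, and reading after $J'$ is exactly the Fourier measurement. By \eqref{read} with $\beta=1/(2q)$, we have $\|J-J'\|\le\sqrt q\,e^{-\Omega(\kappa)}$. Hence $\|J^{\otimes D}-J'^{\otimes D}\|=e^{-\Omega(\kappa)}$. So reading all groups of $(J^{\otimes D}\otimes I)\Psi$ reproduces the ideal answer up to total variation distance $e^{-\Omega(\kappa)}$.

By \eqref{unary}, this state is a uniform superposition over strings $z_1,\dots,z_D\in\{0,1\}^{k_2}$ and $u_1,\dots,u_{m+N}\in\{0,1\}^{k_1}$. Its phase is $\omega$ raised to the cubic polynomial
\[\tfrac q2F(|z_{\kappa+1}|,\dots,|z_D|)+\sum_{i,j}M_{ij}\,|u_i|\,|z_j| .\]
To turn the $Y$ measurements into $X$ measurements, subtract $q/4$ times each variable that is to be measured in the $Y$ basis. The result is $\Phi_M$, which has more than $q$ variables.
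\end{proof}

\section{Classical Hardness of Passing the Test}\label{csec}
Fix a classical randomized polynomial-time prover. For a subspace $W$, define
\[\mu_W(A,B)=\E\,(-1)^{A\cdot y+B\cdot x},\]
where $(x,y)$ is the decoded answer under a random key for $W$. We first show that these correlations do not depend on $W$. The treatment of the leaked vector in Step 2 follows the idea of extended LWE \cite{BLPRS}.

\begin{lemma}[Consistency]\label{consistency}
For all subspaces $W,W'$, all $A\in W\cap W'$ and all $B\in W^\perp\cap W'^\perp$,
\[|\mu_W(A,B)-\mu_{W'}(A,B)|\le2^{-N}.\]
\end{lemma}
\begin{proof}
\emph{Step 1: little of the secret key is needed.} Form $a,b\in\{0,\pm1\}^N$ from $A,B$ by giving each nonzero entry an independent random sign. By the definition of the decoder,
\[\mu_W(A,B)=\E\cos\big(2\pi(a\cdot\eta+b\cdot\tau)/q\big).\]
Fix $a$ and $b$. Since
\[a\cdot\eta=a\cdot\xi''-(Sa)\cdot\xi',\qquad b\cdot\tau=b\cdot c''-(T^\top b)\cdot c',\]
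the cosine can be sampled efficiently from the \emph{view} $(M,Sa,T^\top b)$. It suffices to show that the views for $W$ and $W'$ are indistinguishable.

Define $K_a=I$ if $a=0$. Otherwise define $K_a=I-a_p\,a\,e_p^\top$, where $p$ is the first nonzero position of $a$. We use three properties of this matrix.
\begin{itemize}
\item Each row is orthogonal to $a$ and has at most two nonzero entries, which are $\pm1$.
\item Right multiplication by $K_a$ fixes every row vector in $\Lambda=\{v\in\Z_q^N:va=0\}$. So it maps $\Z_q^N$ onto $\Lambda$.
\item $\|K_a\|\le1+\sqrt N\le2\sqrt\kappa$.
\end{itemize}
Define $K_b$ in the same way.

\emph{Step 2: applying LWE.} Given $P$ and $U\in(\mathbb R/q\Z)^{m\times N}$, choose $S_2\in\Z_q^{\kappa\times N}$ uniformly. Choose $E_2$ with independent centered Gaussian rows of covariance $4\kappa^2I-\kappa K_a^\top K_a\succeq0$. Put
\[C=\lfloor UK_a+PS_2+E_2\rceil\bmod q.\]
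Sample $T$, form $M$, and output $(M,S_2a,T^\top b)$.

Suppose that $U=PS_1+E_1$ consists of $N$ independent LWE columns. Then $S=S_1K_a+S_2$ and $E=E_1K_a+E_2$ are distributed as in a key, and $Sa=S_2a$. So the output is the true view. By a hybrid argument over the columns, replacing $U$ by a uniform matrix changes the expected cosine by at most $2N2^{-\kappa^\delta}$. The size of the distinguishing circuit is bounded by a polynomial that does not depend on $W,a,b$.

\emph{Step 3: for uniform $U$ the views are statistically close.} The integer part of $U$ is uniform and independent of its fractional part. Condition on the fractional part and on $P,S_2,E_2$. The rows of $C$ are now independent, and each is uniform on a coset of $\Lambda$.

Let $H,H'$ belong to $W,W'$, and put $\Delta=\frac q2(H-H')$. The hypotheses give $\Delta a=0$ and $b^\top\Delta=0$ modulo $q$. Put $Y=T\,[P\,|\,C]$. We must compare $Y$ with $Y+[0\,|\,\Delta]$, conditioned on $C$ and $T^\top b$. By Fourier inversion on $\Z_q^{N\times D}$, the total variation distance between the views is at most
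\begin{equation}\label{fourier}
\sum_\Gamma\E\,\Big|\E\big[\omega^{\langle\Gamma,Y\rangle}\ \big|\ C,\,T^\top b\big]\Big|,
\end{equation}
where the sum is over matrices $\Gamma=[\Gamma'\,|\,\Gamma'']$ with $\langle\Gamma'',\Delta\rangle\ne0$.

Fix such a $\Gamma$. Since $b^\top\Delta=0$, we have $\Delta=K_b^\top\Delta=\sum_iv_i\Delta_i$. Here the $v_i^\top$ are the rows of $K_b$, and the $\Delta_i\in\Lambda$ are the rows of $\Delta$. So some $v=v_i$ satisfies $v^\top\Gamma''\Delta_i^\top\ne0$. Let $r_j$ be the $j$-th row of $[P\,|\,C]$, and put $\theta_j=v^\top\Gamma r_j^\top$. The $\theta_j$ are independent. Also $\E\,\omega^{\theta_j}=0$, since the character in question is nontrivial on $\Lambda$. By Cauchy--Schwarz, $\E|1+\omega^{\theta_j}|/2\le2^{-1/2}$.

The vector $v$ has one or two nonzero entries, which are $\pm1$. So the pairs $\{t,t+v\}$ contained in $\{0,1\}^N$ are disjoint and cover at least half of the cube. For each column $t_j$ of $T$, reveal the pair that contains it, or reveal $t_j$ if there is none. This determines $T^\top b$, because $b\cdot v=0$. The paired columns remain independent and uniform in their pairs.

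We have $\langle\Gamma,Y\rangle=\sum_jt_j^\top\Gamma r_j^\top$. Given $C$ and the revealed information, the expectation of $\omega^{\langle\Gamma,Y\rangle}$ therefore has modulus $\prod_{j\text{ paired}}|1+\omega^{\theta_j}|/2$. By Jensen's inequality, each term of \eqref{fourier} is at most $(\frac12+\frac12\cdot2^{-1/2})^m\le0.86^m$. The whole sum is at most $q^{ND}0.86^m\le2^{-\kappa}$.

Altogether the difference is at most $4N2^{-\kappa^\delta}+O(2^{-\kappa})\le2^{-N}$.
\end{proof}

Let $\cG$ be the space of functions $\F^n\to\F$ of degree at most $3$, so that $|\cG|\le2^{n^3}$. For $g\in\cG$, let $p_g$ be its Fourier distribution and $\rho_g$ its autocorrelation:
\[\rho_g(d)=\E_t(-1)^{g(t)+g(t+d)},\qquad p_g(u)=\big(\E_t(-1)^{g(t)+u\cdot t}\big)^2=2^{-n}\sum_d\rho_g(d)(-1)^{d\cdot u}.\]
Let $\mathrm{wt}(A)$ be the number of blocks on which $A$ is nonzero. For uniform $A$ we have $\E(3/4)^{\mathrm{wt}(A)}=(25/32)^{n^4}$.

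The next lemma is proved in Appendix \ref{appB}. It says that the restriction of $F$ to a random affine subspace through two given points is as random as it can be.

\begin{lemma}\label{equi}
Fix $x,A\in\F^N$ and a nonzero $d\in\F^n$. Let $V\in\F^{N\times n}$ be uniform subject to $Vd=A$, and put $g_0(t)=F(x+Vt)$. Let $b$ be an independent uniform bit. For every $g_1\in\cG$,
\[\Big|\Pr[g_0+b=g_1]-\frac{1+(-1)^{F(x)+F(x+A)+g_1(0)+g_1(d)}}{|\cG|}\Big|\le(3/4)^{\mathrm{wt}(A)}.\]
\end{lemma}

\begin{theorem}[The error of a prover is white noise]\label{white}
Suppose that a classical polynomial-time prover has bias $\lambda$. Then there is a classical polynomial-time algorithm that, on input $1^n$, outputs each pair $(g,u)\in\cG\times\F^n$ with probability within $2^{-n^4/4}$ of
\[\frac{\lambda\,p_g(u)+(1-\lambda)2^{-n}}{|\cG|}.\]
\end{theorem}
\begin{proof}
The algorithm is as follows.
\begin{enumerate}
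\item Choose $V\in\F^{N\times n}$ uniformly, and generate a key for its column space $W$.
\item Run the prover and decode its answer to $(x,y)$.
\item Choose $t_0,s\in\F^n$ and $b\in\F$ uniformly.
\item Output the polynomial $\tilde g(t)=F(x+V(t+t_0))+s\cdot t+b$ and the string $\tilde u=V^\top y+s$.
\end{enumerate}
Fix $g$. For each $d\in\F^n$ we compute $\alpha(d)=\E[\mathbf 1_{\tilde g=g}(-1)^{d\cdot\tilde u}]$. With $A=Vd$,
\[\alpha(d)=\E\big[(-1)^{A\cdot y}\varphi_V(x)\big],\qquad\varphi_V(x)=\E_{t_0,s,b}\big[\mathbf 1_{\tilde g=g}(-1)^{d\cdot s}\big].\]
Fix $V$ for a moment. The function $\varphi_V$ is bounded by $1$. It is invariant under translation by $W$, since $t_0$ is uniform. So it is a combination of characters $(-1)^{B\cdot x}$ with $B\in W^\perp$, and its coefficients have $\ell_1$ norm at most $2^{N/2}$. By Lemma \ref{consistency}, we may replace the key for $W$ by a key for $\{0,A\}$. This changes $\alpha(d)$ by at most $2^{-N/2}$. We work in the modified experiment from now on.

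Suppose that $d\ne0$. Then $(A,x,y)$ is distributed exactly as in the test. Conditioned on it, $V$ is uniform subject to $Vd=A$. The event $\tilde g=g$ says that $g_0+b=g_1$, where $g_1(t)=g(t+t_0)+s\cdot(t+t_0)$. Apply Lemma \ref{equi} and average over $t_0$. This gives
\begin{equation}\label{cond}
\Pr[\tilde g=g\mid A,x,y,s]=\frac{1+(-1)^{F(x)+F(x+A)+d\cdot s}\rho_g(d)}{|\cG|}\ \pm\ (3/4)^{\mathrm{wt}(A)}.
\end{equation}
Multiply by $(-1)^{A\cdot y+d\cdot s}$ and take expectations. The first term vanishes on averaging over $s$. Hence
\[\alpha(d)=\lambda\rho_g(d)/|\cG|\pm\epsilon,\qquad\epsilon=(25/32)^{n^4}+2^{-N/2}.\]

Suppose that $d=0$. The key is now for the zero subspace, so $x$ is independent of $V$. Condition on the uniform vector $Ve_1$. Then \eqref{cond} holds with $e_1$ and $Ve_1$ in place of $d$ and $A$. Averaging over $s$ gives $\alpha(0)=1/|\cG|\pm\epsilon$.

Finally, $\Pr[\tilde g=g,\tilde u=u]=2^{-n}\sum_d\alpha(d)(-1)^{d\cdot u}$. The theorem follows, since $\rho_g(0)=1$ and $\epsilon\le2^{-n^4/3}$.
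\end{proof}

\begin{theorem}[Complexity consequences of a prover]\label{collapse}
If a classical polynomial-time prover has bias at least $2^{-n/2}$ for all large $n$, then $\PsP=\PH=\AM$.
\end{theorem}
\begin{proof}
By Appendix \ref{appA}, it suffices to decide in $\AM$ whether a given cubic polynomial $g$ in $n_0$ variables has $\sum_t(-1)^{g(t)}\neq0$. Add unused variables so that there are $n=5n_0$ in all. Then $p_g(0)\ge2^{-2n_0}=2^{-0.4n}$ in the yes case, and $p_g(0)=0$ in the no case.

Let $\pi$ be the probability that the algorithm of Theorem \ref{white} outputs $(g,0)$. Since $|\cG|2^{-n^4/4}\le2^{-2n}$, we have
\[|\cG|\pi\ge2^{-0.9n}-2^{-2n}\ \text{ in the yes case},\qquad|\cG|\pi\le2^{-n}+2^{-2n}\ \text{ in the no case}.\]
The set of random strings leading to the output $(g,0)$ is recognizable in polynomial time. The Goldwasser--Sipser protocol \cite{GS} shows in $\AM$ that such a set has size at least a given threshold, with soundness when the size is at most half of the threshold. This separates the two cases.
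\end{proof}

To handle Samplers with large error we repeat the test in parallel, as is done for weakly verifiable puzzles \cite{CHS}.

\begin{theorem}\label{repeat}
Suppose that a classical polynomial-time algorithm, given the public keys of $n$ independent tests, fails at most $n/10$ of them with probability at least $2^{-n/3}$, for all large $n$. Then $\PsP=\PH=\AM$.
\end{theorem}
\begin{proof}
We build a prover for one test. It picks $j\in[n]$ uniformly, places its own key in position $j$, and generates the other tests itself. It runs the algorithm and computes the scores $Z_1,\dots,Z_{j-1}$. With probability $(2/3)^n\prod_{i<j}(1+Z_i/2)\le1$, it returns the $j$-th answer. Otherwise it returns a uniformly random answer. A random answer makes $y$ uniform and independent of $x$, so its expected score is $1$ if $A=0$ and $0$ otherwise.

Let $\phi$ be the number of failed tests. The following sum telescopes:
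\begin{align*}
\lambda&\ge\frac{(2/3)^n}{n}\sum_{j=1}^n\E\Big[Z_j\prod_{i<j}(1+Z_i/2)\Big]
=\frac2n\big(\E\,3^{-\phi}-(2/3)^n\big)\\
&\ge\frac2n\big(2^{-n/3}3^{-n/10}-(2/3)^n\big).
\end{align*}
Since $\frac13+\frac1{10}\log_23<\frac12<\log_2\frac32$, this is at least $2^{-n/2}$ for large $n$. Now apply Theorem \ref{collapse}.
\end{proof}

\section{Sampling from Distributions of Efficiently Specifiable Polynomial Evaluations}\label{espoly}
We now show that each of the distributions of \cite{FU} can simulate IQP. The method is Kitaev's eigenvalue estimation for permutations \cite{Kitaev}.

Given $\Phi$, consider the following commuting permutations of $\{0,1\}^L\times\Z_q$. The map $\pi_0$ is the identity, $\pi_i$ flips the $i$-th bit for $1\le i\le L$, and $\pi_{L+1}$ adds $1$ to the last coordinate. Let $r=L^2q^4$.

\begin{definition}[$Q_\Phi$]
Let $\Sigma$ be the set of binary strings
\[\Big(b_0,\dots,b_{L+1},\ \pi_0^{|b_0|}\cdots\pi_{L+1}^{|b_{L+1}|}(z,\Phi(z))\Big),\qquad z\in\{0,1\}^L,\ b_i\in\{0,1\}^r .\]
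Put $Q(X)=\sum_{\beta\in\Sigma}\prod_jX_{j,\beta_j}$. The polynomial $Q_\Phi$ is the product of $qL$ copies of $Q$ in disjoint sets of variables.
\end{definition}
The polynomial $Q$ is homogeneous and multilinear. Its monomials are indexed by $(z,b)$, and the index is recovered by reading $b$ and undoing the permutations. So $Q$ and $Q_\Phi$ are Efficiently Specifiable.

\begin{theorem}\label{transfer}
For every standard $\nu$, a classical polynomial-time map takes $\cD_{Q_\Phi,\nu}$ to within total variation distance $2^{-L}$ of $\cD_\Phi$.
\end{theorem}
\begin{proof}
Let $\sigma^2=\E_\nu|X|^2$. Consider the one-qubit measurement in which the outcome $(X_0,X_1)$ has effect
\[\sigma^{-2}\,\nu(X_0)\nu(X_1)\,(X_0,X_1)^*(X_0,X_1).\]
These effects sum to the identity because $\nu$ has mean zero. Applying this measurement to each qubit of the uniform superposition over $\Sigma$ gives exactly $\cD_{Q,\nu}$.

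Expand $2^{-L/2}\sum_z\ket{z,\Phi(z)}$ in the joint eigenbasis of the $\pi_i$. The eigenvalues are $\zeta_0=1$, $\zeta_i=(-1)^{y_i}$ for $1\le i\le L$, and $\zeta_{L+1}=\omega^\alpha$. The eigenvector $(y,\alpha)$ has weight
\[\frac1q\Big|2^{-L}\sum_z\omega^{\alpha\Phi(z)}(-1)^{y\cdot z}\Big|^2 .\]
Under these weights $\alpha$ is uniform, and given $\alpha=\pm1$ the string $y$ has law $\cD_\Phi$. The reduced state of the qubits $b$ is a mixture over $(y,\alpha)$ with these weights. In each component, group $i$ holds $r$ copies of $(\ket0+\zeta_i\ket1)/\sqrt2$.

On a qubit $(\ket0+\zeta\ket1)/\sqrt2$, the outcome $(X_0,X_1)$ has probability $\nu(X_0)\nu(X_1)|X_0+\zeta X_1|^2/(2\sigma^2)$. Write $\overline{X_0}X_1=Re^{i\theta}$. Record $f=\cos\theta$, or $f=0$ if $R=0$. Under $\nu\times\nu$ we have $\E[f|X_0|^2]=\E[f|X_1|^2]=0$, and exchanging $X_0$ with $X_1$ negates $\theta$. So the recorded value has mean $\gamma\,\mathrm{Re}\,\zeta$, where
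\[\gamma=\sigma^{-2}\,\E_{\nu\times\nu}[R\cos^2\theta].\]
For roots of unity, $\gamma=1$ if $\ell=2$ and $\gamma=1/2$ otherwise. For $\mathcal B(0,k)$, H\"older's inequality and $\E X^4\le3k^2$ give $\gamma=(\E|X|)^2/k\ge1/3$.

Let $f_i$ be the average of the recorded values in group $i$. By Hoeffding's inequality, all the $f_i$ are within $1/(100q^2)$ of $\gamma\,\mathrm{Re}\,\zeta_i$, except with probability $e^{-\Omega(L^2)}$. In that case the signs of $f_1,\dots,f_L$ give $y$. Moreover, $|\cos(2\pi\alpha/q)-\cos(2\pi/q)|\ge8/q^2$ whenever $\alpha\ne\pm1$. So $\alpha=\pm1$ exactly when $|f_{L+1}-f_0\cos(2\pi/q)|\le1/q^2$.

A sample of $\cD_{Q_\Phi,\nu}$ consists of $qL$ independent samples of $\cD_{Q,\nu}$. We output $y$ from the first one with $\alpha=\pm1$. The total error is at most $(1-2/q)^{qL}+qLe^{-\Omega(L^2)}\le2^{-L}$.
\end{proof}

\section{Putting it All Together}\label{together}
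\begin{proof}[Proof of Theorem \ref{main}]
Given the public keys $M_1,\dots,M_n$ of $n$ independent tests, let $\Phi$ be the sum of the $\Phi_{M_i}$ in disjoint sets of variables. Then $\cD_\Phi$ is the product of the $\cD_{\Phi_{M_i}}$. By Theorem \ref{quantum}, the answers obtained from a true sample fail their tests independently, each with probability at most $2^{-20}$. So more than $n/10$ of them fail with probability at most $2^n\cdot2^{-2n}=2^{-n}$.

Since $|\Phi|=\mathrm{poly}(n)$, we can choose $c>0$ such that $|\Phi|^c\le n/4$ for large $n$. Suppose that either class has a Sampler with error $1-2^{-|\Phi|^c}$. Using Theorem \ref{transfer} in the second case, and $L\ge n$, we can sample classically within distance $1-2^{-n/4}+2^{-n}$ of $\cD_\Phi$. The resulting answers fail at most $n/10$ tests with probability at least
\[2^{-n/4}-2\cdot2^{-n}\ge2^{-n/3}.\]
Theorem \ref{repeat} completes the proof.
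\end{proof}

The proof uses only the Sampler's average error over an efficiently generated distribution on instances. It also yields two further consequences of Assumption \ref{lwe} and $\PH\ne\AM$. First, $\mathbf{SampBPP}\ne\mathbf{SampBQP}$, and hence $\mathbf{FBPP}\ne\mathbf{FBQP}$ by \cite{Aar}. Second, the repeated test is a one-round proof of quantumness with an efficient classical verifier and no random oracle. An IQP circuit passes it with probability at least $1-2^{-n}$. Every classical polynomial-time algorithm passes it with probability below $2^{-n/3}$ for infinitely many $n$.

We have bypassed the conjectures of \cite{FU}, and they remain open. Our instances are specially constructed and of large polynomial size, so we prove nothing about the Permanent or about uniformly random circuits. The main open problem is to remove Assumption \ref{lwe}. It enters only in Step 2 of Lemma \ref{consistency}, and by \cite{AC} a proof without it cannot relativize.

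\begin{thebibliography}{99}\small
\bibitem{Aar} S. Aaronson. The equivalence of sampling and searching. \emph{Theory Comput. Syst.}, 2014.
\bibitem{AA} S. Aaronson, A. Arkhipov. The computational complexity of linear optics. \emph{Theory of Computing}, 2013.
\bibitem{AC} S. Aaronson, L. Chen. Complexity-theoretic foundations of quantum supremacy experiments. CCC 2017.
\bibitem{ALS} S. Agrawal, B. Libert, D. Stehl\'e. Fully secure functional encryption for inner products, from standard assumptions. CRYPTO 2016.
\bibitem{AGGM} P. Arabadjieva, A. Gheorghiu, V. Gitton, T. Metger. Single-round proofs of quantumness from knowledge assumptions. arXiv:2405.15736.
\bibitem{BDFH} A. Bouland, I. Datta, B. Fefferman, F. Hern\'andez. Exponential improvements to the average-case hardness of BosonSampling. FOCS 2025.
\bibitem{BCMVV} Z. Brakerski, P. Christiano, U. Mahadev, U. Vazirani, T. Vidick. A cryptographic test of quantumness and certifiable randomness from a single quantum device. FOCS 2018.
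\bibitem{BKVV} Z. Brakerski, V. Koppula, U. Vazirani, T. Vidick. Simpler proofs of quantumness. arXiv:2005.04826.
\bibitem{BLPRS} Z. Brakerski, A. Langlois, C. Peikert, O. Regev, D. Stehl\'e. Classical hardness of learning with errors. STOC 2013.
\bibitem{BJS} M. Bremner, R. Jozsa, D. Shepherd. Classical simulation of commuting quantum computations implies collapse of the polynomial hierarchy. \emph{Proc. R. Soc. A}, 2011.
\bibitem{BMS} M. Bremner, A. Montanaro, D. Shepherd. Average-case complexity versus approximate simulation of commuting quantum computations. \emph{Phys. Rev. Lett.}, 2016.
\bibitem{CHS} R. Canetti, S. Halevi, M. Steiner. Hardness amplification of weakly verifiable puzzles. TCC 2005.
\bibitem{CCY} Z. Chen, B. Cheng, Z. Yu. Non-interactive classical verification of quantum computation in the plain model. arXiv:2612.40447.
\bibitem{FU} B. Fefferman, C. Umans. On the power of quantum Fourier sampling. arXiv:1507.05592.
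\bibitem{Fujii} K. Fujii, H. Kobayashi, T. Morimae, H. Nishimura, S. Tamate, S. Tani. Impossibility of classically simulating one-clean-qubit model with multiplicative error. \emph{Phys. Rev. Lett.}, 2018.
\bibitem{GGHL} A. Gheorghiu, A. Gupte, V. Havl\'\i\v{c}ek, Y. Liu. Verifiable quantum advantage and computation via quantum circuit obfuscation. arXiv:2609.40289.
\bibitem{GS} S. Goldwasser, M. Sipser. Private coins versus public coins in interactive proof systems. STOC 1986.
\bibitem{GK} C. Guan, A. Katiyar. Quantum Kravchuk transform using $\mathfrak{su}(2)$ fast-forwarding. arXiv:2606.08443.
\bibitem{IJJS} V. Iyer, S. Jain, S. Jordan, R. Somma. Efficient quantum circuits for high-dimensional representations of SU($n$) and Ramanujan quantum expanders. arXiv:2602.15180.
\bibitem{Kitaev} A. Kitaev. Quantum measurements and the Abelian stabilizer problem. quant-ph/9511026.
\bibitem{KL} F. Koehler, P. K. Leung. Anticoncentration of the permanent in Ginibre ensembles. arXiv:2607.20329.
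\bibitem{Mahadev} U. Mahadev. Classical verification of quantum computations. FOCS 2018.
\bibitem{MY} T. Morimae, T. Yamakawa. Quantum advantage from one-way functions. arXiv:2302.04749.
\bibitem{PW} C. Peikert, B. Waters. Lossy trapdoor functions and their applications. STOC 2008.
\bibitem{Regev} O. Regev. On lattices, learning with errors, random linear codes, and cryptography. \emph{J. ACM}, 2009.
\bibitem{TD} B. Terhal, D. DiVincenzo. Adaptive quantum computation, constant depth quantum circuits and Arthur--Merlin games. \emph{Quantum Inf. Comput.}, 2004.
\bibitem{Toda} S. Toda. PP is as hard as the polynomial-time hierarchy. \emph{SIAM J. Comput.}, 1991.
\bibitem{TO} S. Toda, M. Ogiwara. Counting classes are at least as hard as the polynomial-time hierarchy. \emph{SIAM J. Comput.}, 1992.
\bibitem{TZ} K. Tomer, M. Zhandry. On the cryptographic foundations of interactive quantum advantage. arXiv:2510.05082.
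\end{thebibliography}

\appendix
\section{The Hardness of a Single Fourier Coefficient}\label{appA}
The following argument is known; compare \cite{Fujii}.

\begin{lemma}
If deciding whether $\sum_t(-1)^{g(t)}\ne0$ for a given cubic polynomial $g$ over $\F$ is in $\AM$, then $\PsP=\PH=\AM$.
\end{lemma}
\begin{proof}
The same question for a Boolean circuit $\psi$ is complete for $\coCeP$. Introduce a variable for each of the $k$ gates of $\psi$, which we take to be NAND gates. Let $R_j$ be the quadratic polynomial that vanishes exactly when gate $j$ is evaluated correctly. With new variables $r_j$, put $g=w_{\rm out}+\sum_jr_jR_j$, where $w_{\rm out}$ is the variable of the output gate. Summing over the $r_j$ gives $\sum(-1)^g=2^k\sum(-1)^\psi$. Hence $\coCeP\subseteq\AM$.

Toda and Ogiwara \cite{TO} showed that every language in $\PH$ has a randomized many-one reduction to $\CeP$ with exponentially small two-sided error. Since $\PH$ is closed under complement, the same holds for $\coCeP$. The class $\AM$ is closed under such reductions, so $\PH=\AM$.

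Finally, a nondeterministic machine can guess the answers to $\#\mathbf P$ queries and check them with a $\CeP$ oracle. So $\PsP\subseteq\mathbf{NP}^{\CeP}\subseteq\mathbf{NP}^{\AM}\subseteq\PH$. The reverse inclusion is Toda's Theorem \cite{Toda}.
\end{proof}

\section{Random Restrictions of the Cubic Polynomial}\label{appB}
\begin{proof}[Proof of Lemma \ref{equi}]
After a change of basis in $\F^n$, assume that $d=e_1$. Let $I\subset\cG$ consist of the functions that vanish at $0$ and $e_1$. It has index $4$ and is spanned by the monomials containing at least one of $t_2,\dots,t_n$. The function $g_0$ lies in the coset of $I$ given by $g_0(0)=F(x)$ and $g_0(e_1)=F(x+A)$.

The blocks contribute independently to $g_0$. The first contributes $\prod_{i=1}^3(c_i+L_i)$, where $c_i=x_i+A_it_1$ and the $L_i$ are independent uniform linear forms in $t_2,\dots,t_n$. The other blocks have the same form. For a nonzero linear functional $\varphi$ on $I$, put
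\[\psi(L_1,L_2,L_3)=\varphi\Big(\prod_{i=1}^3(c_i+L_i)-c_1c_2c_3\Big).\]
This is a polynomial of degree at most $3$ in the coefficients of the $L_i$, and it vanishes at zero.

Suppose that $A$ is nonzero on the block, say $A_1=1$. If $\psi$ were identically zero, taking mixed differences would give $\varphi(L_1L_2L_3)=\varphi(c_1L_2L_3)=0$ for all $L_1,L_2,L_3$. These products span $I$, because $t_i^2=t_i$ and $c_1=x_1+t_1$. This contradicts $\varphi\ne0$. So $\psi$ is nonconstant. A nonconstant cubic polynomial over $\F$ takes each value with probability at least $1/8$, and therefore $|\E(-1)^\psi|\le3/4$.

Multiplying over the blocks, every nontrivial Fourier coefficient of the law of $g_0$ on its coset has modulus at most $(3/4)^{\mathrm{wt}(A)}$. By Fourier inversion, each element of the coset has probability $4/|\cG|\pm(3/4)^{\mathrm{wt}(A)}$.

If $g_1(0)+g_1(d)=F(x)+F(x+A)$, then exactly one of $g_1$ and $g_1+1$ lies in the coset. Otherwise neither does. Averaging over $b$ proves the lemma.
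\end{proof}
\end{document}
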